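\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{exam}[lemma]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\pf}[1][Proof]{\noindent{\bf #1:} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{\bf A polynomial time approximation scheme for stochastic load balancing on identical machines with respect to arbitrary symmetric norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_1,\dots,X_n$ be independent nonnegative random variables and let $\|\ \|$ be a symmetric norm on $\R^m$. We show that for every $\varepsilon>0$ a partition $J_1,\dots,J_m$ of $\{1,\dots,n\}$ which minimizes
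\[ \E\Big\|\sum_{i=1}^m\Big(\sum_{j\in J_i}X_j\Big)e_i\Big\| \]
up to a factor $1+\varepsilon$ can be found in randomized polynomial time. This is the stochastic minimum norm load balancing problem of Ibrahimpur and Swamy on identical machines. No constant factor was known for it, and the best previous factor was of order $\log\log m/\log\log\log m$. The proof rests on an almost isometric form of Junge's comparison between independent variables and their disjoint sum.
\end{abstract}

\section*{Introduction and Notation}

Deterministic jobs can be distributed almost optimally over identical machines. Hochbaum and Shmoys \cite{HoS} proved this for the maximal load, and Alon, Azar, Woeginger and Yadid \cite{AAWY} for $\ell_p$-norms. Less is known when the sizes are random and the assignment has to be fixed in advance. Constant factors were obtained for the maximal load by Kleinberg, Rabani and Tardos \cite{KRT}. They were extended to unrelated machines by Gupta, Kumar, Nagarajan and Shen \cite{GKNS} and to $\ell_p$-norms by Molinaro \cite{Mo}. There are approximation schemes for special distributions, notably Poisson distributions \cite{GI,DKLN,IS2}.

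Ibrahimpur and Swamy \cite{IS1} introduced the problem for arbitrary symmetric norms and arbitrary distributions. They obtained the factor $O(\log m/\log\log m)$, even on unrelated machines, and expected that a constant is possible. For identical machines they later reached $O(\log\log m)$ \cite{IS3}. Their reduction and the rounding theorem of Harris and Srinivasan \cite{HS} together give $O(\log\log m/\log\log\log m)$. We settle the case of identical machines by replacing this factor with $1+\varepsilon$. Unrelated machines are not considered here.

Let us fix the setting. The norm $\|\ \|$ on $\R^m$ is invariant under permutations and changes of signs, and $\|e_1\|=1$. Thus $\|x\|_\infty\le\|x\|\le\|x\|_1$. The norm is given by an oracle for its values. The {\it jobs} $X_1,\dots,X_n\ge0$ are independent, and each is given by a finite list of rational values and probabilities. An {\it assignment} is a partition $J_1,\dots,J_m$ of the jobs, with empty sets allowed. Its {\it loads} are $S_i=\sum_{j\in J_i}X_j$, and $\OPT$ is the least possible value of $\E\|S\|$.

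For a random vector $S$ with nonnegative coordinates we put
\[ H_S(s)=\sum_i\Pb(S_i>s),\qquad \Phi_S(t)=\sum_i\E(S_i-t)_+=\int_t^\infty H_S(s)\,ds . \]
Then $H_S$ is the distribution function of the disjoint sum of the $S_i$. Let $h^*$ be the non-increasing rearrangement of this sum on $[0,m]$. Our approach comes from the case $p=1$ of the main theorem of \cite{J}; see also \cite{GLSW,MS}, and \cite{IS1} for a related result.

\begin{theorem}[M. Junge]\label{junge}
If $S_1,\dots,S_m\ge0$ are independent, then $\E\|S\|$ and $\|\sum_{k=1}^m(\int_{k-1}^kh^*)e_k\|$ are equivalent up to absolute constants.
\end{theorem}

The point for us is that $\Phi_S$ is additive over the machines, so a linear program can control it. This leads to the following result.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is a randomized polynomial time algorithm which, given the jobs and a symmetric norm, finds with probability at least $3/4$ an assignment with
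\[ \E\|S\|\le(1+\varepsilon)\,\OPT . \]
\end{theorem}

Polynomial means polynomial in $m$ and the length of the input. Randomness and the norm are needed only to make a final choice.

\begin{theorem}\label{list}
For every $\varepsilon>0$ there is a deterministic polynomial time algorithm which, given $m$ and the jobs, produces a list of assignments containing a $(1+\varepsilon)$-optimal one for every symmetric norm.
\end{theorem}

A single assignment cannot replace the list, even if we allow a large constant factor (Example \ref{ex}). Hence methods which treat all norms at once, like that of \cite{IS3}, cannot give a constant.

Some loss in Theorem \ref{junge} is unavoidable. The vector $e_1$ and a vector of $m$ independent Bernoulli variables of mean $1/m$ have the same $h^*$, but their expected maxima are $1$ and about $1-1/e$. Our key estimate says that a bounded number of coordinates is responsible for this.

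\begin{theorem}\label{comp}
Let $0<\beta<1$. Let $S$ and $S'$ be random vectors in $\R^m_+$, each with independent coordinates, and assume $\E\|S\|\le1$. Put
\[ \tau=\inf\{s\ge0: H_S(s)\le\beta^{-4}\},\qquad I=\{i:\E(S_i-\tau)_+>\beta^{11}\}. \]
Then $|I|\le2\beta^{-15}$. Moreover, $\E\|S'\|\le\E\|S\|+C\beta$, provided that
\begin{enumerate}
\item[a)] $\Phi_{S'}(t)\le\Phi_S(t)+\beta$ for all $t\ge0$,
\item[b)] $\sum_{i\in I}\sup_{t\ge0}|\E(S_i'-t)_+-\E(S_i-t)_+|\le\beta$,
\item[c)] $\E(S_i'-\tau)_+\le2\beta^{11}$ for $i\notin I$.
\end{enumerate}
\end{theorem}

The letter $C$ stands for absolute constants. From section 2 on we fix a rational $0<\eta\le10^{-3}$ and put $\lambda=1+\eta$ and $u=2/\eta$. We let $U\le 8/\eta$ be the least power of $\lambda$ with $U\ge2u$. Constants in $O(\ )$ may depend on $\eta$. An {\it accuracy} is a number $\rho$ such that $1/\rho$ is an integer which is large in terms of $\eta$. We then write $\Lambda=\ln\ln(1/\rho)$.

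Theorem \ref{comp} is proved in section 1. In section 2 we show that, at accuracy $\rho$, the jobs on one machine interact on only $O(\Lambda)$ scales. Section 3 describes sums of jobs on these scales by few states. In section 4 we use this description twice, with a fine accuracy for most machines and a coarse one for the few machines which are lost in rounding a linear program.

\section{The comparison estimate}

In this section $S$ is as in Theorem \ref{comp}, $H=H_S$ and $\Phi=\Phi_S$. Independence gives $\Pb(\max_iS_i>s)\ge1-e^{-H(s)}\ge\frac12\min(H(s),1)$. Therefore
\begin{equation}\label{top}
\int_0^\infty\min(H,1)\le2,\qquad \tau\le2,\qquad \Phi(\tau)\le2\beta^{-4}.
\end{equation}
The last inequality proves the bound on $|I|$.

For a finite nonnegative sequence $x$ of any length let
\[ \nu_x(s)=|\{i:x_i>s\}|,\qquad \Psi_x(t)=\sum_i(x_i-t)_+=\int_t^\infty\nu_x . \]
The sum of its $\ell$ largest terms is the $K$-functional $|x|_\ell=\inf_{t\ge0}(\ell t+\Psi_x(t))$. As in \cite[section 1]{J}, duality and Abel summation give a set $\Omega$ of vectors $\omega\in\R_+^m$ with $\sum_\ell\omega_\ell\le1$ such that $\|x\|=\sup_{\omega\in\Omega}\sum_\ell\omega_\ell|x|_\ell$. We perturb this formula by a small multiple of the disjoint sum. For $\gamma\ge0$ let
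\[ F_\gamma(x)=\sup_{\omega\in\Omega}\sum_{\ell=1}^m\omega_\ell\inf_{t\ge0}\big(\ell t+\Psi_x(t)+\gamma\Phi(t)\big). \]
Then $F_0=\|\ \|$ on $\R^m_+$. The function $F_\gamma$ is symmetric, and it is increasing and $1$-Lipschitz in each coordinate. It is convex because the bracket is jointly convex in $(x,t)$. For $\delta,\zeta\ge0$ we have
\begin{equation}\label{mono}
\Psi_x\le\Psi_y+\delta\Phi+\zeta\quad\Longrightarrow\quad F_\gamma(x)\le F_{\gamma+\delta}(y)+\zeta .
\end{equation}

\begin{lemma}\label{pert}
$\E F_\gamma(S)\le\E\|S\|+4\gamma$.
\end{lemma}

\pf Where $H>0$ we have $(H-2\nu_S)_+\le\min\{H,(\nu_S-H)^2/H\}$, and $\nu_S(s)$ has variance at most $H(s)$. By (\ref{top}), the variable $\zeta=\int_0^\infty(H-2\nu_S)_+$ satisfies $\E\zeta\le2$. Since $\Phi\le2\Psi_S+\zeta$, we get $F_\gamma(S)\le(1+2\gamma)\|S\|+\gamma\zeta$.\qed

We now use Poisson approximation in the manner of Le Cam \cite{LC}; see \cite{LY} for its use in stochastic optimization. For $R=S$ or $R=S'$ let $\widetilde R$ be the sequence which consists of the $R_i$ with $i\in I$ and, for every $i\notin I$, of a Poisson$(1)$ number of copies of $R_i$. All these variables are independent. Note that $H_{\widetilde R}=H_R$.

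\begin{lemma}\label{poi}
Assume a) and c). Then $R$ and $\widetilde R$ can be coupled so that $|\Psi_R-\Psi_{\widetilde R}|\le4\beta\Phi+\zeta$ on $[0,\infty)$, where $\zeta\ge0$ and $\E\zeta\le C\beta$.
\end{lemma}

\pf Put $\tau_1=\tau+\beta^6$ and note that $\Phi_R(\tau)\le3\beta^{-4}$. We integrate $|\nu_R-\nu_{\widetilde R}|$ over three intervals. The coupling matters only for the last one.

Let $\nu$ be $\nu_R(s)$ or $\nu_{\widetilde R}(s)$. It is a sum of independent Bernoulli and Poisson variables with mean $H_R(s)$. Hence its variance is at most $H_R$ and its fourth central moment is at most $H_R+3H_R^2$. For $s<\tau$ we have $w=H+H_R\ge\beta^{-4}$, and so
\[ \E\big(|\nu-H_R|-\beta w\big)_+\le\frac{4w^2}{(\beta w)^3}\le4\beta . \]
Moreover $\int_t^\infty2\beta w\le4\beta\Phi(t)+2\beta^2$. Thus $[0,\tau)$ accounts for the term $4\beta\Phi$ and contributes at most $18\beta$ to $\E\zeta$.

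The interval $[\tau,\tau_1]$ contributes at most $\int_\tau^{\tau_1}2\sqrt{H_R}\le2(\beta^6\Phi_R(\tau))^{1/2}\le4\beta$.

For $i\notin I$ let $q_i=\Pb(R_i>\tau_1)\le2\beta^5$. The number of copies of $R_i$ in $\widetilde R$ which exceed $\tau_1$ is Poisson$(q_i)$. Its monotone coupling with $1_{\{R_i>\tau_1\}}$ has expected distance $2(e^{-q_i}-1+q_i)\le q_i^2$. We draw the values above $\tau_1$ for both from one independent sequence, and we use the same $R_i$ in both for $i\in I$. Then
\[ \E\int_{\tau_1}^\infty|\nu_R-\nu_{\widetilde R}|\le\sum_{i\notin I}q_i\,\E(R_i-\tau_1)_+\le6\beta . \]
This proves the lemma.\qed

\pf[Proof of Theorem \ref{comp}] An increasing convex $1$-Lipschitz function on $[0,\infty)$ has the form $\varphi(x)=\varphi(0)+\int(x-t)_+d\pi(t)$, where $\pi\ge0$ has mass at most one. Hence, if $\E(Y'-t)_+\le\E(Y-t)_++\delta$ for all $t\ge0$, replacing an independent coordinate $Y'$ by $Y$ lowers $\E F_\gamma$ by at most $\delta$.

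We pass from $\widetilde{S'}$ to $\widetilde S$ in this way. By b), the coordinates in $I$ cost at most $\beta$. The other terms are a Poisson$(m')$ number of independent variables, where $m'=m-|I|$. Their common law is the average of the laws with $i\notin I$. By a) and b) each replacement costs at most $2\beta/m'$, so these terms cost at most $2\beta$. Using (\ref{mono}) and the two lemmas, we obtain
\begin{align*}
\E\|S'\|&\le\E F_{4\beta}(\widetilde{S'})+C\beta\le\E F_{4\beta}(\widetilde S)+C\beta\\
&\le\E F_{8\beta}(S)+C\beta\le\E\|S\|+C\beta .
\end{align*}
This completes the proof.\qed

\section{The estimate for a single machine}

For a set $J$ of jobs let $S_J=\sum_{j\in J}X_j$ and $Z_J^t=\sum_{j\in J}\min(X_j,t)$. As in \cite{KRT} we separate the truncated part from the rest. For $b\ge1$,
\begin{equation}\label{split}
(S_J-bt)_+\le\sum_{j\in J}(X_j-t)_++(Z_J^t-bt)_+,\qquad\mbox{with equality if }b=1 .
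\end{equation}
Summed over the machines, the first term on the right does not depend on the assignment. We will control the second term by few values of $t$. The tool is the stopping argument of Hoffmann-J\o rgensen \cite{HJ}.

\begin{lemma}\label{stop}
Let $Z$ be a finite sum of independent variables with values in $[0,s]$. Then for $b,r\ge0$
\[ \E(Z-b-s-r)_+\le\Pb(Z>b)\,\E(Z-r)_+ . \]
\end{lemma}

\pf Condition on the first index at which the partial sum exceeds $b$. This partial sum is at most $b+s$. The sum of the later terms is independent of the condition and stochastically smaller than $Z$.\qed

Let $\rho$ be an accuracy and let $\T\subset(0,U]$ be a finite set containing $U$. For a family $Y=(Y^s)_{s\in\T}$ of random variables and $0<t\le U$ define
\[ D_b(Y,\T,t)=\min\Big\{\min_{s\in\T,\ \rho\le s\le t}\frac ts\,\E(Y^s-bs)_+\ ,\ \min_{s\in\T,\ s\ge t}\E Y^s\Big\}. \]
Since $Z_J^t/t$ decreases and $Z_J^t$ increases with $t$, we always have
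\begin{equation}\label{cert}
\E(Z_J^t-bt)_+\le D_b(Z_J,\T,t).
\end{equation}
For a suitable small set $\T$, depending on $J$, little is lost here.

\begin{prop}\label{few}
Let $G\subset(0,U]$ be a finite set of powers of $\lambda$ containing $U$. For every $J$ there is a set $\T\subset G$ with $U\in\T$ and $|\T|=O(\Lambda)$ such that for all $t\in G$
\[ D_\lambda(Z_J,\T,t)\le\E(Z_J^t-t)_++3\eta\,\E(S_J-t)_++2\rho . \]
\end{prop}

\pf We drop the index $J$ and put $g(t)=\E(S-t)_+/t$.

First consider the points $t$ with $t<\rho$ or $g(t)\ge1/\eta$. They satisfy $t\le\eta\E(S-t)_++\rho$. For $0\le k\le\lceil1/\eta\rceil$ we put into $\T$ the largest $s\in G$ with $\E Z^s\le k\eta\E S$, if there is one. One of these points satisfies $s\ge t$ and
\[ \E Z^s\le\E Z^t+\eta\E S\le\E(Z^t-t)_++\eta\E(S-t)_++2t . \]
This is the required estimate.

Since $tg(t)$ decreases, any two points with $1/2<g(t)<1/\eta$ have ratio at most $2/\eta$. So $G$ contains $O(1)$ such points, and we put them all into $\T$. For a point $t\in\T$ with $t\ge\rho$ the estimate holds with $s=t$.

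Let $\delta_k=2^{-2^k}$ and let $k_0=O(\Lambda)$ be minimal with $\delta_{k_0}\le\rho/U$. We divide the remaining points into the bands $\delta_{k+1}<g\le\delta_k$ for $0\le k<k_0$ and the last band $g\le\delta_{k_0}$. Let $t_0$ be the least point of a band. We put into $\T$ the $O(1)$ points of the band below $3t_0/\eta$, and its first point $s\ge3t_0/\eta$ if there is one. Then $\lambda s\ge s+3t_0$, and Lemma \ref{stop} gives
\[ \E(Z^s-\lambda s)_+\le\Pb(S>2t_0)\,\E(S-t_0)_+\le t_0\,g(t_0)^2\le\eta s\,\delta_k^2 . \]
Thus $D_\lambda(Z,\T,t)\le\eta t\delta_{k+1}$ for every $t\ge s$ in the band. This is at most $\eta\E(S-t)_+$ if $k<k_0$, and at most $\rho$ if $k=k_0$.\qed

\section{The combinatorial estimate}

Fix an accuracy $\rho$ and $0<t\le U$. We call nonnegative variables $Y,Y'$ {\it $(t,\rho)$-close with constant $c$} if
\begin{align*}
\E Y&\le(1+c\eta)\E Y'+c\rho^2,\\
\E(Y-r)_+&\le\E\big((1+c\eta)Y'+c\eta^2t-r\big)_++c\rho^2\qquad(-\infty<r\le4t),
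\end{align*}
and the same holds with $Y$ and $Y'$ exchanged. Two such relations with constant $c\le1/\eta$ compose to one with constant $3c$.

We also need a relation which behaves well under long sums. For $\mu\ge1$ write $Y\preceq_{\mu,\delta}Y'$ if $\E(Y-r)_+\le\E(\mu Y'-r)_++\delta$ for all $r\le4t$. It has three properties.
\begin{enumerate}
\item[(S)] If $Y_j\preceq_{\mu,\delta_j}Y_j'$, then the independent sums satisfy $\sum Y_j\preceq_{\mu,\sum\delta_j}\sum Y_j'$.
\item[(T)] If $Y\preceq_{\mu,\delta}Y'\preceq_{\mu',\delta'}Y''$, then $Y\preceq_{\mu\mu',\delta+\mu\delta'}Y''$.
\item[(M)] If $Y_1,Y_2,\dots$ are i.i.d.\ and $k\le\mu k'$, then $\sum_{j\le k}Y_j\preceq_{\mu,0}\sum_{j\le k'}Y_j$.
\end{enumerate}
For (S) replace one term at a time, and (T) is immediate. In (M) we may assume $k>k'$. Then the mean of the first $k'$ terms, conditioned on $\sum_{j\le k}Y_j$, has the mean of all $k$ terms as its expectation, and Jensen's inequality applies.

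Let $1/\theta=\lceil2\eta^{-3}\ln(1/\rho)\rceil$. A {\it grid variable} takes values in $\theta t\,\mathbb Z_+$. We denote by $\widehat Y$ the random rounding of $Y$ to the two neighbouring grid values with $\E(\widehat Y|Y)=Y$. The {\it $\mu$-cell} of a grid variable $Y$ records, for $r=0$ and for every $r=\theta t\mu^k\le4t$ with $k\ge0$, the least integer $l\ge0$ such that $\E(Y-r)_+\le\rho^5\mu^l$.

\begin{lemma}\label{cell}
i) Grid variables with the same $\mu$-cell satisfy $Y\preceq_{\mu,\rho^5}Y'$.

ii) Let $Y_1,\dots,Y_k\ge0$ be independent, $k\le\rho^{-3}$. Let $\bar Y_j$ be independent grid variables such that $\bar Y_j$ and $\widehat Y_j$ have the same $\lambda$-cell. Then $\sum Y_j$ and $\sum\bar Y_j$ are $(t,\rho)$-close with constant $3$.
\end{lemma}

\pf i) At the recorded points we have $\E(Y-r)_+\le\mu\E(Y'-r)_++\rho^5$. Both sides are affine on $[0,\theta t]$, so the inequality holds there too. Every $r\in[0,4t]$ therefore has a point $r'\in[r/\mu,r]$ at which it holds. Monotonicity gives $\E(Y-r)_+\le\mu\E(Y'-r/\mu)_++\rho^5$. The case $r<0$ follows from $r=0$.

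ii) By i) and (S), the sums $\sum\widehat Y_j$ and $\sum\bar Y_j$ satisfy $\preceq_{\lambda,\rho^2}$ in both directions. The sums $\sum Y_j$ and $\sum\widehat Y_j$ have the same mean, and $\sum Y_j\preceq_{1,0}\sum\widehat Y_j$ by Jensen's inequality. For the converse we condition on $Y_j$ and use $e^\eta-1\le\lambda\eta$ to get $\E\exp(\frac\eta{\theta t}(\widehat Y_j-\lambda Y_j))\le1$. Hence
\[ \E\Big(\sum\widehat Y_j-\lambda\sum Y_j-\eta^2t\Big)_+\le\frac{\theta t}\eta e^{-\eta^3/\theta}\le\rho^2 . \]
These estimates combine to give the assertion.\qed

An {\it automaton} is a rooted binary tree with a finite set of {\it states} at every node. At an inner node certain pairs of states of the two children are called {\it moves}, and every move produces a state of the node. A {\it run} is a consistent choice of one state at every node and one move at every inner node. It is determined by its leaf states.

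A {\it flow} assigns nonnegative values to the states and moves subject to two rules. The value of a state of an inner node is the sum over the moves which produce it. The value of a state below the root is the sum over the moves which use it. We identify a run with its indicator function. Every flow is a nonnegative combination of runs, and every integral flow is a sum of runs (compare \cite{MRC}). Indeed, start at a root state of positive value, descend along moves of positive value, subtract the largest possible multiple of the run so found, and repeat. This takes polynomial time.

\begin{prop}\label{sketch}
Let $\T\subset(0,U]$ consist of $O(\Lambda)$ rational numbers. Consider a finite list of items. Each item has one of $O(\ln(1/\rho))$ colours and, for every $t\in\T$, an explicitly given variable $Y^t\ge0$ with $\E Y^t\le1$. In time polynomial in $1/\rho$ and the data one can construct the following.
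\begin{enumerate}
\item[i)] A partition of the items into $e^{O(\Lambda^3)}\le1/\rho$ types. Items of one type have the same colour and, for every $t\in\T$, the same $\lambda$-cell of $\widehat Y^t$.
\item[ii)] An automaton with $e^{O(\Lambda^6)}$ states and moves whose leaves are the types. The states of each leaf are intervals which partition $\{0,\dots,\rho^{-2}\}$, and every choice of leaf states extends to a run.
\item[iii)] Variables $M_\sigma=(M^t_\sigma)_{t\in\T}$ for every root state $\sigma$, with the following property. Take a family of items, with repetitions allowed, whose numbers of items of each type lie in the leaf states of a run ending in $\sigma$. Then the independent sum of their variables $Y^t$ is $(t,\rho)$-close to $M^t_\sigma$ with constant $9$.
\end{enumerate}
\end{prop}

\pf A $\lambda$-cell has $O(\ln(1/\theta))=O(\Lambda)$ entries, each with $O(\ln(1/\rho))$ possible values. This proves i). We choose one item of each type $p$ and call its rounded variables $\bar Y_p^t$. For an integer vector $v=(v_p)$ let $\bar Y^t(v)$ be the independent sum of $v_p$ copies of $\bar Y^t_p$ for all $p$.

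Take a balanced binary tree on the types. Its height is at most $h=O(\Lambda^3)$. Put $\mu=1+\eta/(2h)$, so that $\mu^h\le\lambda$. We construct the states from the leaves upwards by trimming, as is usual in dynamic programming \cite{IK}. Each state gets a representative vector supported on the leaves below its node.

The leaf states are $\{0\}$ and the nonempty sets of integers in $[\lambda^k,\lambda^{k+1})\cap[1,\rho^{-2}]$, represented by their least elements. At an inner node every pair is a move. If the two representatives are $v'$ and $v''$, the move produces the list of the $\mu$-cells of $\bar Y^t(v'+v'')$, $t\in\T$. For each state obtained we keep one such sum $v'+v''$ as its representative.

All means are at most $\rho^{-3}$. So a $\mu$-cell has $O(h\Lambda)$ entries with $O(h\ln(1/\rho))$ possible values each, and a node has $e^{O(\Lambda^6)}$ states. A cell depends only on the mean and on the probabilities of the grid values up to $4t$. These are computed exactly by convolution. This proves ii).

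Let $\bar v$ represent the root state $\sigma$ and put $M_\sigma^t=\bar Y^t(\bar v)$. Suppose that $v$ leads to $\sigma$. We apply (M) at the leaves, and (S), (T) and Lemma \ref{cell} i) at the inner nodes. The factors multiply only along a branch, so their product is at most $\lambda\mu^h\le\lambda^2$. Each of the at most $1/\rho$ inner nodes adds an error of at most $\lambda^2\rho^5$. Hence $\bar Y^t(v)$ and $M^t_\sigma$ satisfy $\preceq_{\lambda^2,\rho^2}$ in both directions. In particular they are close with constant $3$, and Lemma \ref{cell} ii) gives iii).\qed

From now on $a=1+27\eta$. If $U\in\T$, we attach to a root state $\sigma$ the computable numbers
\[ d_\sigma(t)=D_{a^3}(M_\sigma,\T,t). \]

\begin{lemma}\label{both}
Suppose that $Z^s_J$ is $(s,\rho)$-close to $M^s_\sigma$ with constant $27$ for all $s\in\T$. Then for $0<t\le U$
\[ \E(Z_J^t-a^5t)_+\le a\,d_\sigma(t)+27U\rho,\qquad d_\sigma(t)\le aD_\lambda(Z_J,\T,t)+27U\rho . \]
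\end{lemma}

\pf We have $a^5-27\eta^2\ge a^4$ and $a^3-27\eta^2\ge a\lambda$. So closeness gives
\begin{align*}
\E(Z_J^s-a^5s)_+&\le a\,\E(M_\sigma^s-a^3s)_++27\rho^2,\\
\E(M_\sigma^s-a^3s)_+&\le a\,\E(Z_J^s-\lambda s)_++27\rho^2 .
\end{align*}
The means satisfy the corresponding inequalities. The factors $t/s$ in the definition of $D$ are at most $U/\rho$. Now use (\ref{cert}).\qed

\section{Application to load balancing}

Let $\beta$ be a rational number which is a sufficiently small multiple of $\min(\varepsilon,1)$, and let $\eta=\beta^{17}$. Let $N$ be the maximum of $m$, $n$ and a sufficiently large constant depending on $\eta$. We put
\[ \rho_1=N^{-2},\qquad W=\lceil e^{\Lambda_1^4}\rceil,\qquad \rho_0=W^{-3},\qquad\mbox{where }\Lambda_k=\ln\ln(1/\rho_k). \]
Then $W=N^{o(1)}$ and $\Lambda_0=O(\ln\Lambda_1)$. In particular $e^{O(\Lambda_0^6)}=(\ln N)^{o(1)}$.

To {\it guess} an object means to try all of its polynomially many possible values. Guesses for which a step fails are dropped, and every other guess contributes one assignment to the list. For the analysis we fix a norm and an optimal assignment $J_1,\dots,J_m$, and we follow the correct guesses.

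We have $\frac1m\sum\E X_j\le\OPT\le\sum\E X_j$. After guessing a power of two and rescaling we may therefore assume $1/2<\OPT\le1$. Let $S^u$ denote the loads of the truncated jobs $\min(X_j,u)$, and let $\Delta=\sum_j\E(X_j-u)_+$.

\begin{lemma}\label{cap}
Every assignment satisfies $\E\|S\|\le\E\|S^u\|+\Delta$. If $\E\|S\|\le1$, then also $\E\|S^u\|+\Delta\le\E\|S\|+2\eta$.
\end{lemma}

\pf The first assertion is the triangle inequality. For the second, let $A=\{\max_jX_j>u\}$ and $q=\sum_j\Pb(X_j>u)$. Then $1-e^{-q}\le\Pb(A)\le1/u$, and hence $q\le2/u$. The event that exactly one job exceeds $u$ shows
\[ 1\ge\E\|S\|1_A\ge(1-1/u)(\Delta+uq). \]
Thus $\E\|S\|1_A\ge\Delta+uq-2/u$. Given $X_j>u$, the expectation of $\|S^u\|$ is at most $u+1$. So $\E\|S^u\|1_A\le uq+q$. Since $S=S^u$ outside $A$, we obtain $\E\|S\|-\E\|S^u\|\ge\Delta-4/u$.\qed

\pf[Proof of Theorem \ref{list}] We truncate the jobs at $u$ and then set aside those of mean less than $N^{-2}$. Jobs which are set aside go to the first machine at the end, and this costs at most their total mean. Let $S$ now denote the loads of the fixed assignment for the remaining truncated jobs, and let $\Phi=\Phi_S$. Then $\E\|S\|\le1$, so every job and every load has mean at most one. By Lemma \ref{cap} it suffices to reach the value $\E\|S\|+C\beta$.

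For every set $J$ of truncated jobs, Lemma \ref{stop} gives
\begin{equation}\label{far}
\E(S_J-2u)_+\le\Pb(S_J>u)\,\E S_J\le(\E S_J)^2/u .
\end{equation}
The first inequality and (\ref{top}) yield $\Phi(U)\le H_S(u)\le\eta$.

\medskip
\noindent{\it Step 1. The disjoint sum.} Let $t_*$ be the largest power of $\lambda$ not exceeding $\eta/m$. For each power $t$ of $\lambda$ in $[t_*,U]$ let $B(t)$ be the least number $\eta\lambda^k\ge\Phi(t)$ with $k\ge0$ an integer. Since $\Phi\le m$, this is a monotone map between two ordered sets of size $O(\ln N)$. So we can guess $B$, as in \cite{CS,IS1}.

Let $G$ consist of $U$ and, for each value of $B$, the least $t$ at which it is attained. Let $G_0=\{t\in G:B(t)\le W^2\}$. Then $U\in G_0$ and $|G_0|=O(\ln W)$.

\medskip
\noindent{\it Step 2. Two descriptions of a machine.} A {\it pattern} is a pair of sets $U\in\T_0\subset\T_1\subset G$ with $\T_0\subset G_0$ and $|\T_k|=O(\Lambda_k)$. We fix the constants so that the following choice is a pattern for every $J_i$. The set $\T_0$ comes from Proposition \ref{few} for $G_0$ and $\rho_0$, and $\T_1$ is the union of $\T_0$ with the set obtained for $G$ and $\rho_1$. There are $e^{O(\Lambda_1^2)}$ patterns, and $e^{O(\Lambda_0^2)}$ possible sets $\T_0$.

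Let $b_j\in\{1,2,4,\dots\}$ be minimal with $b_j\E X_j\ge\rho_0$. Then $b_j\le N^2$. We call a job {\it large} if $b_j=1$ and {\it small} otherwise. A small job has mean less than $2\rho_0/b_j$.

For every pattern we apply Proposition \ref{sketch} with $\rho_1$ and $\T_1$. The items are the jobs, with colours $b_j$ and variables $\min(X_j,t)$. This gives the {\it fine} types and automata. We regard types of different patterns as different, so there are $e^{O(\Lambda_1^3)}$ fine types $p$ altogether. The colour of $p$ is denoted by $b_p$.

For every $\T_0$ we apply Proposition \ref{sketch} again, with $\rho_0$ and $\T_0$. There is now one item for each fine type $p$ of a pattern with first set $\T_0$. We call it the {\it bundle} of $p$. Its variable at $t$ is the sum of $b_p$ independent copies of $\bar Y_p^t$, and its colour tells whether $b_p=1$. This gives the {\it coarse} types and automata. Together they have only $(\ln N)^{o(1)}$ states and moves.

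A {\it configuration} $v$ is a pattern together with numbers $v_p\in\{0,\dots,n\}$ for its fine types. For all other types we put $v_p=0$. We say that $v$ contains $\lfloor v_p/b_p\rfloor$ bundles of $p$, and we require that it contain at most $\rho_0^{-2}$ bundles of each coarse type. Thus $v$ has a fine root state $\sigma(v)$, and its bundles have a coarse run $R(v)$ with root state $\gamma(v)$. Each $J_i$, with its pattern, has a configuration, because it contains at most $1/\rho_0$ bundles.

We record two facts.
\begin{enumerate}
\item[(F1)] Suppose that $J$ consists exactly of the jobs of a family of bundles, with $b_p$ jobs of type $p$ for each bundle of $p$, and that this family has coarse root state $\gamma$. Then $Z_J^s$ is $(s,\rho_0)$-close to $M^s_\gamma$ with constant $27$ for $s\in\T_0$.
\item[(F2)] A set $J$ with configuration $v$ has a subset $J^\circ$ as in (F1), with root state $\gamma(v)$, such that $\E(S_J-S_{J^\circ})\le2W\rho_0$.
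\end{enumerate}
In (F1) there are at most $N^2\rho_0^{-3}\le\rho_1^{-3}$ jobs. So Lemma \ref{cell} ii), with accuracy $\rho_1\le\rho_0$, allows us to pass to the variables $\bar Y_p^s$, and then Proposition \ref{sketch} iii) applies. For (F2) we remove fewer than $b_p$ jobs of each small type.

\medskip
\noindent{\it Step 3. The program.} Put $e(t)=\sum_j\E(X_j-t)_+$ and
\[ k_v(t)=\begin{cases}\max\{d_{\sigma(v)}(t),\ d_{\gamma(v)}(t)-W^{-2}\}&\mbox{if }t\in G_0,\\ d_{\sigma(v)}(t)&\mbox{if }t\in G\setminus G_0.\end{cases} \]
Let $I$ be the set from Theorem \ref{comp}. For every coarse root state $\gamma$ we guess the number $h_\gamma$ of machines $i\in I$ with this state. We also guess the set $\Gamma$ of coarse root states of the machines outside $I$. Since $|I|=O(1)$, there are $N^{o(1)}$ possibilities.

We look for $y_v\ge0$, and for $x_{jp}\ge0$ whenever job $j$ has fine type $p$, such that
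\begin{enumerate}
\item[(P1)] $\sum_px_{jp}=1$ for all $j$, $\ \sum_jx_{jp}=\sum_vy_vv_p$ for all $p$, and $\sum_vy_v=m$;
\item[(P2)] $e(t)+\sum_vy_vk_v(t)\le a^2B(t)+\eta$ for all $t\in G$;
\item[(P3)] the flow $z=\sum_vy_vR(v)$ on the coarse automata is integral;
\item[(P4)] $z_\gamma\ge h_\gamma$ for all coarse root states, with equality if $\gamma\notin\Gamma$.
\end{enumerate}
The fixed assignment gives a solution. Only (P2) needs an argument. Let $v$ be the configuration of $J_i$. We apply the second inequality of Lemma \ref{both} to $J_i$ and $\sigma(v)$, and to $J_i^\circ\subset J_i$ and $\gamma(v)$. The coarse errors are at most $(27U+2a)\rho_0\le W^{-2}$. So Proposition \ref{few} gives
\[ k_v(t)\le a\,\E(Z^t_{J_i}-t)_++3a\eta\,\E(S_i-t)_++(27U+2a)\rho_1 . \]
Summing over $i$ and using the equality in (\ref{split}), we get (P2).

There are too many variables $y_v$ to write down, so we replace them by flows. We refine each fine automaton. A leaf state now records $v_p$ exactly. An inner state records in addition the number of bundles of each coarse type below its node, and moves which make such a number exceed $\rho_0^{-2}$ are deleted. This multiplies the number of inner states by at most $(\rho_0^{-2}+1)^{(\ln N)^{o(1)}}=N^{o(1)}$.

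The runs of the refined automata are exactly the configurations. The leaf states determine the $v_p$, and the root state determines $k_v$ and $R(v)$. Hence (P1)--(P4) become a linear system of polynomial size in $x$, $z$ and the flows on the refined automata. Only the $(\ln N)^{o(1)}$ coordinates of $z$ have to be integers.

By the theorem of Lenstra \cite[section 5]{Le}, see also \cite{Ka}, a mixed integer linear program of length $L$ with $k$ integer variables can be solved in time $2^{k^C}L^C$. (Jansen \cite{Ja} used such programs for deterministic scheduling.) So we find a solution in polynomial time and decompose its flows into runs. Keeping $x$ and $z$ fixed, we are left with at most $W$ linear conditions on $y$. Passing to a basic solution, we may assume that at most $W$ of the $y_v$ are positive.

\medskip
\noindent{\it Step 4. Rounding.} We create $\lfloor y_v\rfloor$ {\it regular} machines with configuration $v$. Let $r_v=y_v-\lfloor y_v\rfloor$. By (P3) the flow $\sum_vr_vR(v)$ is integral. It is therefore a sum of $\sum_vr_v\le W$ coarse runs, and we create one {\it spare} machine for each. There are now $m$ machines, and exactly $z_\gamma$ of them have coarse root state $\gamma$.

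Let $i$ be a spare machine and $q$ a coarse type of its automaton. The run of $i$ has an interval $A_{iq}$ as its state at the leaf $q$. For a bundle $p$ of type $q$, let $n_{ip}$ be the average of $\lfloor v_p/b_p\rfloor$, with weights $r_v$, over those $v$ for which $R(v)$ uses this leaf state. The total weight of these $v$ equals the number of spare machines which use the state. Therefore
\begin{equation}\label{frac}
\min A_{iq}\le\sum_{p\in q}n_{ip}\le\max A_{iq},\qquad\sum_in_{ip}=\sum_vr_v\lfloor v_p/b_p\rfloor .
\end{equation}

Consider the large jobs first. Each sends one unit to the fine types according to $x$. A type $p$ keeps the integral amount $\sum_v\lfloor y_v\rfloor v_p$ and sends $n_{ip}$ to the pair $(i,q)$ with $p\in q$. By (P1) and (\ref{frac}) this is a network flow which respects the integral bounds $\min A_{iq}$ and $\max A_{iq}$. So there is also an integral network flow. It places all large jobs, fills the regular machines exactly, and respects the intervals of the spare machines.

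For the small types we round each $n_{ip}$ up or down so that the sums over $p\in q$ lie in $A_{iq}$. This fixes the bundles of every spare machine. The number of jobs of type $p$ now required by all machines differs from $\sum_jx_{jp}$ by at most $2Wb_p$. Again by integrality of network flows, we can give each small job to one of its types while changing each sum $\sum_jx_{jp}$ by at most one.

Type $p$ then has a surplus or a deficit of at most $3Wb_p$ jobs. We set the surplus aside. We fill a deficit with {\it phantom} jobs, which are independent copies of some job of type $p$. The surplus and phantom jobs have total mean at most $6W^2\rho_0=6/W$.

Let $S'$ be the vector of loads, with the phantoms included. Deleting the phantoms does not increase the norm. So the actual assignment has value at most $\E\|S'\|+6/W+1/N$.

\medskip
\noindent{\it Step 5. Comparison with $S$.} By (P4) we can number the new machines so that, for $i\in I$, the new and the old machine $i$ have the same coarse root state, while every other new machine has the coarse root state of some old machine outside $I$.

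Suppose that the new machine $i$ and the old machine $i'$ have the same coarse root state. Recall that $Z^U_J=S_J$ and $\eta^2U\le8\eta$. Applying (F1) and (F2) with $s=U$, we obtain
\begin{equation}\label{same}
\E S_i'\le2,\qquad|\E(S'_i-r)_+-\E(S_{i'}-r)_+|\le C\eta
\end{equation}
for $0\le r\le4U$. By (\ref{far}) this holds for all $r\ge0$.

Now let $t\in G$. By (\ref{split}),
\[ \Phi_{S'}(a^5t)\le e(t)+\frac6W+\sum_i\E(Z_i^t-a^5t)_+, \]
where $Z^t_i$ refers to the new machine $i$. By Lemma \ref{both}, a regular machine with configuration $v$ contributes at most $ak_v(t)+27U\rho_1$ to the sum. If $t\in G_0$, then by (F1) and Lemma \ref{both} the spare machines together contribute at most
\[ a\sum_vr_vd_{\gamma(v)}(t)+27UW\rho_0\le a\sum_vr_vk_v(t)+\eta . \]
If $t\notin G_0$, they contribute at most their total mean, which is at most $2W\le\eta B(t)$. In both cases (P2) gives
\[ \Phi_{S'}(a^5t)\le(1+C\eta)B(t)+C\eta\qquad(t\in G). \]

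For every real $t\ge t_*$ there is $s\in G$ with $s\le\lambda t$ and $B(s)\le\lambda\Phi(t)+\eta$. Here we use $B(U)=\eta$ if $t>U$. Moreover, $\Phi_{S'}$ is $m$-Lipschitz and $mt_*\le\eta$. Therefore $\Phi_{S'}(a^5\lambda t)\le(1+C\eta)\Phi(t)+C\eta$ for all $t\ge0$. For a suitable $A=1+C\eta$ the vector $S''=S'/A$ thus satisfies $\Phi_{S''}\le\Phi+C\eta$. It also satisfies (\ref{same}), with a larger constant.

Since $\eta=\beta^{17}$ and $|I|\le2\beta^{-15}$, conditions a), b) and c) of Theorem \ref{comp} hold for $S''$ when $\beta$ is small. We conclude that
\[ \E\|S'\|\le A(\E\|S\|+C\beta)\le\E\|S\|+C\beta . \]
The algorithm has not used the norm, so the theorem is proved.\qed

\pf[Proof of Theorem \ref{main}] Each member of the list comes with a guessed scale. In this scale consider the number $\E\|S^u\|+\Delta$. By Lemma \ref{cap} it is an upper bound for the true value of the assignment. For the correct guesses we have just shown that it is at most $(1+C\beta)\OPT$.

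In every guessed scale we have $0\le\|S^u\|\le nu$ and $\OPT\ge1/(2m)$. By Hoeffding's inequality, polynomially many samples determine all these numbers up to $\beta\,\OPT$ with probability at least $3/4$. We convert the estimates to the original scale and return the assignment with the smallest one.\qed

\begin{rem}\rm
The problem is strongly NP-hard already for deterministic jobs and the norm of $\ell_\infty$. So the running time in Theorem \ref{main} cannot also be polynomial in $1/\varepsilon$ unless $\mathrm{NP}\subset\mathrm{BPP}$. In our proof the degree of the polynomial depends on $\varepsilon$, and we have not tried to make it small.
\end{rem}

\begin{exam}\label{ex}
For every integer $K\ge2$ there are $m$ and a set of jobs such that every assignment misses the optimum by a factor at least $K/6$ for one of the norms $|\ |_\ell$.
\end{exam}

\pf Take $2K^2$ sorts of jobs and $m/K$ jobs of each sort. Let $A_1,\dots,A_d$ be all the sets of $K$ sorts. Put
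\[ q_1=\frac12,\qquad r_k=\frac{q_k^K}d,\qquad q_{k+1}=\frac{r_k}{8K},\qquad s_k=(4K)^k . \]
Choose $m$ so that $m/K$, $m/d$ and all $\ell_k=mr_k$ are integers. A job takes the value $s_k$ with probability $q_k$ for each $k$ such that its sort belongs to $A_k$. Otherwise it is zero.

Fix $k$. Give each machine one job with sort in $A_k$ and $2K-1$ other jobs. The values up to $s_k$ contribute at most $2s_k$ to a load. The larger values have total mean $m\sum_{l>k}q_ls_l\le\ell_ks_k$. So the optimum for $|\ |_{\ell_k}$ is at most $3\ell_ks_k$.

An arbitrary assignment contains $m$ disjoint groups of $K$ jobs, each group on one machine. For some $k$ we can select $m/d$ groups all of whose sorts lie in $A_k$. Let $Z$ count the selected groups in which every job equals $s_k$. Then $Z$ is binomial with mean $\ell_k$, and hence
\[ \E\min(Z,\ell_k)=\ell_k-\tfrac12\E|Z-\ell_k|\ge\ell_k/2 . \]
Since $|S|_{\ell_k}\ge Ks_k\min(Z,\ell_k)$, the assertion follows.\qed

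\end{document}
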